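\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dimH}{\dim_{\mathrm H}}

\title[Salem self-similar measures]{Hausdorff-dimension drop for\\
Salem self-similar measures of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 28A80; Secondary 11R06, 60G50}
\keywords{Bernoulli convolution, Salem number, self-similar measure,
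Hausdorff dimension, $L^q$ dimension}

\begin{document}

\begin{abstract}
Let $\beta$ be a Salem number of degree $d$, and let $\nu$ be a
self-similar measure with ratios of the form $\pm\beta^{-k}$ and
translations in $\Q(\beta)$. We prove that $\nu$ has Hausdorff dimension
less than one if and only if its $L^q$ dimension is less than one at
$q=d/(d-2)$. In particular, the dimension drops as soon as one map of
ratio $r$ has weight greater than $|r|^{2/d}$. The proof bounds the
entropy of a random composition stopped at a rare block. In degree four
we obtain a sharper criterion: the dimension drops if and only if some
composition has probability greater than its contraction ratio. This
contains the theorem of Cheng, Fang, Ma, and Zhang on quartic Salem
Bernoulli convolutions. Finally, for every Salem number we construct an
absolutely continuous measure in the same class, so both outcomes occur.
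\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\beta$ be a Salem number of degree $d$. Thus $\beta>1$ is an
algebraic integer, $\beta^{-1}$ is one of its conjugates, and the
remaining $d-2\ge2$ conjugates have modulus one. A \emph{$\beta$-system}
is a finite family of maps
\[
 \varphi_i(x)=r_ix+t_i,\qquad
 r_i\in\{\pm\beta^{-1},\pm\beta^{-2},\ldots\},\qquad t_i\in\Q(\beta).
\]
A probability vector $(p_i)$ determines a unique probability measure
$\nu=\sum_ip_i\,\varphi_i\nu$. The maps $x/\beta$ and $x/\beta+1$ give
the Bernoulli convolutions. We ask when $\dimH\nu<1$, where $\dimH\nu$ is
the least Hausdorff dimension of a Borel set of full measure.

Recent progress concerns Bernoulli convolutions with $d=4$. For equal
weights, singularity was proved in~\cite{OpenAI}. Cheng, Fang, Ma, and
Zhang proved a drop in correlation dimension~\cite{CFMZ1} and then, by a
separate entropy argument, a drop in Hausdorff
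dimension~\cite[Theorem~1.1]{CFMZ2}. In~\cite{CFMZ3} they extend this to
all biases and improve the numerical bounds. They also show, for every
Salem number in $(1,2)$, that two R\'enyi dimensions can agree only when
both equal one. That result does not decide whether full Hausdorff
dimension forces full $L^q$ dimension for any $q>1$.

We show that it does, for every $\beta$-system and with an explicit $q$.
Choose $i_1,i_2,\ldots$ independently with law $(p_i)$, and put
$g_n=\varphi_{i_1}\circ\cdots\circ\varphi_{i_n}$. Let $\pi_n$ be the law
of the map $g_n$, so that words giving the same map are merged. Write
$\dot g$ for the slope of an affine map $g$, and $r(g)=|\dot g|$. From
now on,
\[
 q=\frac d{d-2},\qquad Z_n=\sum_g\pi_n(g)^q\,r(g)^{1-q}.
\]
If $\mathcal D_n$ is the partition of $\R$ into dyadic intervals of
length $2^{-n}$, the $L^q$ dimension is
\[
 D_q(\nu)=\liminf_{n\to\infty}\frac{-\log_2S_n}{(q-1)n},
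 \qquad S_n=\sum_{I\in\mathcal D_n}\nu(I)^q.
\]

\begin{theorem}\label{thm:main}
For every Salem number $\beta$, every $\beta$-system, and every
probability vector, the following are equivalent:
\begin{enumerate}
\item[(i)] $\dimH\nu<1$;
\item[(ii)] $D_q(\nu)<1$;
\item[(iii)] $Z_n>1$ for some $n\ge1$.
\end{enumerate}
If $\delta=1-D_q(\nu)>0$, then
\[
 (\delta/2)^{C/\delta}\le1-\dimH\nu\le\delta,
\]
where $C$ depends on the system but not on the weights.
\end{theorem}

The case $n=1$ gives an explicit condition in every degree.

\begin{corollary}\label{cor:explicit}
If $\sum_ip_i^q|r_i|^{1-q}>1$, then $\dimH\nu<1$. In particular, this
holds if $p_i>|r_i|^{2/d}$ for one index $i$.
\end{corollary}

The last condition places no restriction on the other maps. It therefore
applies to measures of arbitrarily large similarity dimension. For
Bernoulli convolutions, Feng and Wang~\cite{FW} used exact overlaps to
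find singular biased measures with similarity dimension above one.
Corollary~\ref{cor:explicit} covers every bias whose R\'enyi entropy of
order $q$ is below $\log\beta$. For example, take Lehmer's number
$\beta=1.17628\ldots$, of degree ten, and weights $(0.05,0.95)$. The
similarity dimension exceeds $1.22$, but $\dimH\nu<1$ because
\[
 Z_1=\beta^{1/4}(0.05^{5/4}+0.95^{5/4})
 >1.0413\,(0.05\cdot0.47+0.95\cdot0.987)>1.
\]

For $d=4$, Theorem~\ref{thm:main} says that the Hausdorff and correlation
dimensions drop together. In this degree the order $q=2$ can be raised
to infinity.

\begin{theorem}\label{thm:quartic}
Let $\beta$ be a quartic Salem number. For every $\beta$-system and every
probability vector,
\[
 \dimH\nu<1\quad\Longleftrightarrow\quad
 \pi_n(g)>r(g)\ \text{ for some $n$ and some $g$}.
\]
If $\dimH\nu=1$, then $\nu(I)\le C|I|\log^3(1/|I|)$ for every interval
$I$ with $0<|I|\le1/2$.
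\end{theorem}

For the equal-weight Bernoulli convolutions, such a map $g$ is found by a
short count of words. We thereby recover \cite[Theorem~1.1]{CFMZ2} in
Corollary~\ref{cor:fair}.

One might expect the dimension to drop for every $\beta$-system, at least
when $d=4$. This is false in every degree.

\begin{theorem}\label{thm:example}
For every Salem number $\beta$ there are a $\beta$-system and a positive
probability vector for which $\nu$ has a bounded density.
\end{theorem}

These systems use several ratios, of both signs. Absolutely continuous
examples were known for certain Pisot numbers; see~\cite{Bremont}.

Two questions remain open for $d\ge6$. We do not decide whether the
equal-weight Bernoulli convolution satisfies the conditions of
Theorem~\ref{thm:main}, and we do not know whether the order $d/(d-2)$
can be increased.

\subsection{The waiting-time estimate and the proofs}

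Suppose that a set $B$ of maps of ratio $\beta^{-\ell}$ has probability
$\rho$. We compose random maps until a block falls in $B$, which takes
about $1/\rho$ blocks. Recording the last block costs $\log\#B$ in
entropy, while it contracts by $\beta^{-\ell}$. A lattice count in the
manner of Garsia~\cite{Garsia} shows that the earlier blocks cost the
logarithm of their contraction, plus about $(d/2)\log(1/\rho)$. Of this
excess, $\log(1/\rho)$ records the waiting time, and each of the $d-2$
unit-circle directions contributes $\frac12\log(1/\rho)$. Hence the
dimension drops when $\beta^\ell\rho^{d/2}$ is much larger than $\#B$.
The exponent conjugate to $d/2$ is $q$.

This argument was suggested by directed polymers. In $D$ spatial
dimensions, weak disorder forces moments of all orders below $1+2/D$, by
Junk~\cite[Corollary~1.3]{Junk}, and Junk and Lacoin~\cite{JL} use rare
favourable regions to prove a loss of free energy. Here $D=d-2$. We use
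no result about polymers.

For Theorem~\ref{thm:quartic} we use the delayed differences
of~\cite{CFMZ1,CFMZ2}, found independently in~\cite{OpenAI}. With unequal
ratios the Fourier transform is a matrix product, and its dominant term
can cancel. The new step shows that complete cancellation forces a
bounded density. Theorem~\ref{thm:example} rests on a positivity theorem
of Einsiedler, Mouat, and Tuncel~\cite{EMT}.

Sections~\ref{sec:waiting} and~\ref{sec:moments} prove
Theorem~\ref{thm:main}. Sections~\ref{sec:seeds} and~\ref{sec:returns}
prove Theorem~\ref{thm:quartic}, and Section~\ref{sec:example} proves
Theorem~\ref{thm:example}.

\section{Waiting times and the entropy deficit}\label{sec:waiting}

Write $d=2m+2$, so that $q=1+1/m$. Let $\OO$ be the ring of integers of
$\Q(\beta)$. Let $x\mapsto\tilde x$ be the embedding that sends $\beta$
to $\beta^{-1}$, and let $\sigma=(\sigma_1,\ldots,\sigma_m)$ list one
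embedding from each complex pair. The map $x\mapsto(x,\tilde x,\sigma x)$
identifies $\OO$ with a lattice in
\[
 V=\R\times\R\times\C^m.
\]
After a dilation we may assume that every $t_i$ lies in $\OO$. Fix a
compact interval $I_0\ni0$ with $\varphi_i(I_0)\subset I_0$ for all $i$.

For a finite composition $g$ of the $\varphi_i$, possibly empty, write
$r(g)=\beta^{-k(g)}$, and put $\kappa=\max_ik(\varphi_i)$. The number
$g(0)$ is a sum of terms $\pm t_i\beta^{-j}$ with distinct exponents
$0\le j<k(g)$. Since $\beta$ is a unit, $g(0)\in\OO$, and
\begin{equation}\label{eq:sizes}
 |g(0)|\le C,\qquad |\widetilde{g(0)}|\le C\beta^{k(g)},\qquad
 |\sigma g(0)|\le Ck(g).
\end{equation}
In this section and the next, constants do not depend on the weights. We
write $H$ for Shannon entropy and $\chi=-\sum_ip_i\log|r_i|$.

\begin{lemma}\label{lem:count}
Let $g$ be a random finite composition with
$\E k(g)+\E|\sigma g(0)|^2\le T$, where $T\ge1$. Then
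\[
 H(g)\le\E k(g)\log\beta+\frac d2\log T+C.
\]
\end{lemma}

\begin{proof}
Fix $k$ and a unit cube in $\C^m$. By \eqref{eq:sizes} and the
discreteness of $\OO$ in $V$, at most $C\beta^k$ compositions $h$ have
$k(h)=k$ and $\sigma h(0)$ in this cube. The weights
\[
 w(h)=\beta^{-k(h)}\exp\bigl(-(k(h)+|\sigma h(0)|^2)/T\bigr)
\]
therefore have total mass at most
$CT^m\sum_{k\ge0}e^{-k/T}\le CT^{d/2}$. Gibbs' inequality
$H(g)\le-\E\log w(g)+\log\sum_hw(h)$ gives the result.
\end{proof}

\begin{lemma}\label{lem:martingale}
For every integrable stopping time $\tau\ge1$,
\[
 \E\max_{j\le\tau}|\sigma g_j(0)|^2\le C\,\E\tau.
\]
\end{lemma}

\begin{proof}
Fix $l\le m$ and put $u_i=\sigma_l(r_i)$. Then $|u_i|=1$ and $u_i\ne1$,
so $|1-\sum_ip_iu_i|\ge\min_i(1-\operatorname{Re}u_i)>0$. Hence
\[
 x_0=\frac{\sum_ip_i\sigma_l(t_i)}{1-\sum_ip_iu_i}
\]
is bounded independently of the weights. The process
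$Y_j=\sigma_l(\dot g_j)x_0+\sigma_l(g_j(0))$ has increments
\[
 Y_j-Y_{j-1}=\sigma_l(\dot g_{j-1})
 \bigl(u_{i_j}x_0+\sigma_l(t_{i_j})-x_0\bigr).
\]
They are bounded and have conditional mean zero. Doob's inequality for
the stopped martingale gives
$\E\max_{j\le\tau}|Y_j-Y_0|^2\le C\E\tau$. Since
$|Y_j-\sigma_l(g_j(0))|=|x_0|$, summing over $l$ proves the lemma.
\end{proof}

We now stop the composition at the first occurrence of a prescribed set
of blocks.

\begin{proposition}\label{prop:waiting}
There is $C_0\ge1$ with the following property. If $B$ is a finite set of
maps with $r(g)=\beta^{-\ell}$ for all $g\in B$, and $\rho=\pi_n(B)>0$,
then
\[
 1-\dimH\nu\ge\frac{\rho}{n\chi}
 \log\frac{\beta^\ell(\rho/n)^{d/2}}{C_0\,\#B}.
\]
\end{proposition}

\begin{proof}
Divide the indices into consecutive blocks of length $n$. Let $\tau$ be
the end of the first block whose composition lies in $B$. Then
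$\E\tau=n/\rho$, and $g_\tau=g_{\tau-n}\circ b$ with $b\in B$. By Wald's
identity,
\[
 \chi_\tau:=-\E\log r(g_\tau)=\frac{n\chi}\rho
 =\bigl(\E k(g_{\tau-n})+\ell\bigr)\log\beta.
\]
By Lemma~\ref{lem:martingale}, we may apply Lemma~\ref{lem:count} to
$g_{\tau-n}$ with $T=Cn/\rho$. This gives
\begin{equation}\label{eq:stopped}
\begin{split}
 H(g_\tau)&\le H(g_{\tau-n})+\log\#B\\
 &\le\chi_\tau-\ell\log\beta+\frac d2\log\frac n\rho+\log\#B+C.
\end{split}
\end{equation}

Repeating the stopping rule cuts the index sequence into independent
words. Their compositions $h_1,h_2,\ldots$ all have the law $\lambda$ of
$g_\tau$. The point $X=\lim_jg_j(0)$ has law $\nu$ and lies in the
interval $h_1\circ\cdots\circ h_N(I_0)$. This interval has length
$|I_0|\prod_{j\le N}r(h_j)$ and $\nu$-measure at least
$\prod_{j\le N}\lambda(h_j)$. By the strong law, the lower local
dimension of $\nu$ at $X$ is almost surely at most
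$H(g_\tau)/\chi_\tau$. Hence $\dimH\nu\le H(g_\tau)/\chi_\tau$, and
\eqref{eq:stopped} completes the proof.
\end{proof}

\section{Finite moments and Hausdorff dimension}\label{sec:moments}

We first extract a suitable set $B$ from a large value of $Z_n$.

\begin{lemma}\label{lem:extract}
There is $C_1$ such that $Z_n\ge C_1n^4$ implies
$1-\dimH\nu\ge e^{-C_1n}$.
\end{lemma}

\begin{proof}
Suppose that every set $B$ as in Proposition~\ref{prop:waiting} satisfies
\begin{equation}\label{eq:weak}
 \beta^\ell(\rho/n)^{m+1}\le eC_0\,\#B.
\end{equation}
Fix $\ell$, and list the positive masses $\pi_n(g)$ with $k(g)=\ell$ as
$a_1\ge a_2\ge\cdots$. The first $j$ maps have total mass at least
$ja_j$. Applying \eqref{eq:weak} to them and taking $m$-th roots gives
\[
 \beta^{\ell(q-1)}a_j^q\le Cn^q/j.
\]
There are at most $C^n$ values of $j$ and at most $\kappa n$ values of
$\ell$. Thus $Z_n\le Cn^{q+2}\le Cn^4$.

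If $C_1$ is large, the hypothesis therefore gives a set $B$ that violates
\eqref{eq:weak}. For this set, $\rho/n\ge\beta^{-\kappa n/(m+1)}$, and
Proposition~\ref{prop:waiting} gives $1-\dimH\nu\ge\rho/(n\chi)$. Since
$\chi\le\kappa\log\beta$, the lemma follows.
\end{proof}

The next estimate combines a lattice count with the submultiplicativity
argument of Peres and Solomyak~\cite{PS}. Put
$C_2=\lceil\log2/\log\beta\rceil$ and
$Z_n^*=\max_{1\le j\le C_2n}Z_j$.

\begin{lemma}\label{lem:submult}
For $n\ge1$ and $n'\ge0$,
\[
 S_{n+n'}\le Cn^4\,2^{-(q-1)n}Z_n^*\,S_{n'}.
\]
\end{lemma}

\begin{proof}
Let $w$ be the law of the first $g_j$ with $r(g_j)\le2^{-n}$. Then
$\nu=\sum_gw(g)\,g\nu$, and on the support of $w$,
\begin{equation}\label{eq:w}
 \beta^{-\kappa}2^{-n}<r(g)\le2^{-n},\qquad
 w(g)\le\sum_{j=1}^{C_2n}\pi_j(g).
\end{equation}
For $I\in\mathcal D_n$, let $G(I)$ be the set of maps in this support
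for which $g(I_0)$ meets $I$. For a fixed value $k$ of $k(g)$, the
lattice points $\beta^kg(0)$ with $g\in G(I)$ lie in a box. Its first two
sides are bounded and its other $2m$ sides are $O(n)$, by
\eqref{eq:sizes}. Hence
\begin{equation}\label{eq:multiplicity}
 \#G(I)\le Cn^{2m}.
\end{equation}
Each map belongs to boundedly many sets $G(I)$. Since $2m(q-1)=2$,
H\"older's inequality and \eqref{eq:w} give
\begin{equation}\label{eq:w-moment}
 \sum_Iw(G(I))^q\le Cn^2\sum_gw(g)^q\le Cn^{2+q}2^{-(q-1)n}Z_n^*.
\end{equation}

If $I'\in\mathcal D_{n+n'}$ is contained in $I$, then
\[
 \nu(I')^q\le w(G(I))^{q-1}\sum_{g\in G(I)}w(g)\,\nu(g^{-1}I')^q.
\]
For fixed $g$, the intervals $g^{-1}I'$ are disjoint and have length
comparable to $2^{-n'}$. Thus $\sum_{I'}\nu(g^{-1}I')^q\le CS_{n'}$. Sum
over $I'$ and $I$, and apply \eqref{eq:w-moment}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
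The general inequality $D_q(\nu)\le\dimH\nu$, valid for $q>1$
\cite{FLR}, shows that (i) implies (ii). It also gives the upper bound
for the deficit.

Iterating Lemma~\ref{lem:submult}, and using that $S_n$ is
nonincreasing, we obtain
\begin{equation}\label{eq:Z-lower}
 Z_n^*\ge C^{-1}n^{-4}\,2^{(q-1)\delta n}\qquad(n\ge1).
\end{equation}
Thus (ii) implies (iii).

Merging atoms can only increase the sum of their $q$-th powers, so
$Z_{jn}\ge Z_n^j$. If $Z_n>1$, then Lemma~\ref{lem:extract} applies at
length $jn$ for large $j$. Hence (iii) implies (i).

Finally, take $n=\lceil C\delta^{-1}\log(2/\delta)\rceil$ with $C$
large. By \eqref{eq:Z-lower}, some $j\le C_2n$ satisfies
$Z_j\ge C_1j^4$. Lemma~\ref{lem:extract} gives
$1-\dimH\nu\ge e^{-C_1C_2n}$, which is the stated lower bound.
\end{proof}

Corollary~\ref{cor:explicit} follows because
$Z_1\ge\sum_ip_i^q|r_i|^{1-q}$ and $(q-1)/q=2/d$.

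\section{Quartic systems and nonvanishing seeds}\label{sec:seeds}

In this section and the next, $d=4$, and we assume that $\pi_n(g)>r(g)$
for some $n$ and $g$. We discard maps of weight zero. Constants may now
depend on the weights. Write $e(t)=e^{2\pi it}$ and
$\widehat\nu(u)=\int e(ux)\,d\nu(x)$.

\subsection{A matrix product}

We begin with a renewal representation like the one used for Pisot
numbers in~\cite{Bremont}. Let $\Gamma$ be the multiplicative group
generated by the $r_i$. Each $r_i$ generates a subgroup of finite index,
so every element of $\Gamma$ of sufficiently small modulus is a product
of the $r_i$. Let $\gamma^{-1}$ be the slope of a high even iterate of
$g$. Then $\gamma$ is a power of $\beta$, and $\zeta=\sigma\gamma$ has
modulus one and is not a root of unity.

Call $s\in\Gamma$ a state if $\beta^{-\kappa}<|s|\le1$. Starting from
$s$, stop at the first $j$ with $|s|r(g_j)\le\gamma^{-1}$, record the
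digit $a=sg_j(0)\in\OO$, and move to the state $s'=\gamma s\dot g_j$. Let
$P_a(s,s')$ be the probability of this outcome. Keep only the states
accessible from $1$.

Since $\gamma^{-1}/s$ is a product of the $r_i$, the stochastic matrix
$P=\sum_aP_a$ has a positive column at the state $1$. Its stationary row
vector $\alpha$ is therefore positive. The choice of $\gamma$ also gives
a digit $a_0$ with
\begin{equation}\label{eq:overweight}
 P_{a_0}(1,1)>\gamma^{-1}.
\end{equation}

Give $V$ the pairing
$\langle(u,v,z),(u',v',z')\rangle=uu'+vv'+2\operatorname{Re}(zz')$. On
$\OO$ this is the trace form, so it takes integer values there. Put
\[
 M(y)=\sum_aP_a\,e(\langle a,y\rangle),\qquad
 T(u,v,z)=(\gamma u,\gamma^{-1}v,\zeta z).
\]
Then $M$ is $\OO$-periodic and $T\OO=\OO$.

Let $\nu_s$ be the image of $\nu$ under multiplication by $s$. The
reversed chain gives a second family of compactly supported measures
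$\lambda_s$, of mass $\alpha_s$, determined by
\[
 \lambda_{s'}=\sum_{a,s}P_a(s,s')\,
 \bigl(x\mapsto(x+\tilde a)/\gamma\bigr)\lambda_s.
\]
The column $\mathbf v=(\widehat\nu_s)_s$ and the row
$\mathbf w=(\widehat\lambda_s)_s$ satisfy
\begin{equation}\label{eq:cocycle}
 \mathbf v(u)=M(u,0,0)\,\mathbf v(u/\gamma),\qquad
 \mathbf w(v)=\mathbf w(v/\gamma)\,M(0,v/\gamma,0).
\end{equation}
Neither $\nu_1=\nu$ nor $\lambda_1$ has a bounded density. Indeed, such a
density $f$ would satisfy
$\|f\|_\infty\ge\gamma P_{a_0}(1,1)\|f\|_\infty$, contrary to
\eqref{eq:overweight}.

\subsection{Dominant directions}

The positive column makes $P$ a strict contraction on $\ker\alpha$ for
the norm $\|h\|=\max_{s,s'}|h_s-h_{s'}|$. Consider the cone
\[
 \mathcal K=\{c(\one+h):c\in\C\setminus\{0\},\ \alpha h=0,\ \|h\|\le1\}.
\]
By continuity, there are $\theta<1$ and a neighbourhood $\mathcal U$ of
$P$ with the following properties. Each $M\in\mathcal U$ sends
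$c(\one+h)\in\mathcal K$ to a vector $c'(\one+h')\in\mathcal K$, the map
$h\mapsto h'$ is $\theta$-Lipschitz, and
\begin{equation}\label{eq:cone}
\begin{gathered}
 \|h'\|\le\theta,\qquad \|h'\|\le\theta\|h\|+C\|M-P\|,\\
 c'/c=1+\alpha(M-P)(\one+h).
\end{gathered}
\end{equation}
The analogous contraction holds for row vectors near $\alpha$. Moreover,
the second exterior power of $P$ has spectral radius below one. After
shrinking $\mathcal U$ and increasing $\theta<1$, every product $A$ of
$n$ matrices from $\mathcal U$ therefore satisfies
\begin{equation}\label{eq:rank-one}
 \frac A{\alpha A\one}
 =\frac{A\one}{\alpha A\one}\cdot\frac{\alpha A}{\alpha A\one}
 +O(\theta^n).
\end{equation}

Choose $\varepsilon>0$ so that $M(u,v,z)\in\mathcal U$ whenever
$|u|,|v|,|z|<3\varepsilon$, even if $u,v,z,\bar z$ are treated as
independent complex variables. For $y$ in this region, define
\begin{align*}
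 \Phi^+(y)&=\lim_{n\to\infty}\frac{\alpha A_n}{\alpha A_n\one},
 &A_n&=M(T^ny)\cdots M(Ty),&&\text{if }y=(0,v,z),\\
 \Phi^-(y)&=\lim_{n\to\infty}\frac{A_n\one}{\alpha A_n\one},
 &A_n&=M(y)\cdots M(T^{-n}y),&&\text{if }y=(u,0,z).
\end{align*}
By the contraction property, these limits are uniform, also for complex
variables. Thus $\Phi^\pm$ are real analytic. We have $\Phi^+(0)=\alpha$,
$\Phi^-(0)=\one$, and $\Phi^\pm(-y)=\overline{\Phi^\pm(y)}$. Writing
$\propto$ for equality up to a nonzero scalar, we also have
\begin{equation}\label{eq:invariance}
\begin{aligned}
 \Phi^+(Ty)M(Ty)&\propto\Phi^+(y),&\Phi^+(0,v,0)&\propto\mathbf w(v),\\
 M(y)\Phi^-(T^{-1}y)&\propto\Phi^-(y),&\Phi^-(u,0,0)&\propto\mathbf v(u).
\end{aligned}
\end{equation}

Let $\xi\in\OO\setminus\{0\}$ satisfy $|\sigma\xi|<\varepsilon$, and let
$|z|<\varepsilon$. The points
\[
 y^-=(\xi,0,z),\qquad y^+=(0,-\tilde\xi,z-\sigma\xi)
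\]
are congruent modulo $\OO$. Their common orbit oscillates with amplitude
$|z|$ in the distant past and with amplitude $|z-\sigma\xi|$ in the
distant future. Take the least $n_0\ge1$ with
$\gamma^{-n_0}(|\xi|+|\tilde\xi|)<\varepsilon$, and put
\begin{equation}\label{eq:weight}
 W_\xi(z)=\Phi^+(T^{n_0}y^+)\,M(T^{n_0}y^-)\cdots M(T^{1-n_0}y^-)\,
 \Phi^-(T^{-n_0}y^-).
\end{equation}
This function is real analytic on $|z|<\varepsilon$, and
$W_{-\xi}(-z)=\overline{W_\xi(z)}$.

\subsection{Seeds and a closed loop}

We need one seed that leaves amplitude zero and one that returns to it.

\begin{lemma}\label{lem:seeds}
For every $0<\delta<\varepsilon$, there are nonzero $\xi,\eta\in\OO$
with $|\sigma\xi|,|\sigma\eta|<\delta$ such that $W_\xi(0)\ne0$ and
$W_\eta(\sigma\eta)\ne0$.
\end{lemma}

\begin{proof}
Write points of $V$ as $(u,w)$ with $w\in\R\times\C$, and put
$\xi^*=(\tilde\xi,\sigma\xi)$. If $|\xi^*|<\delta$, then
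\eqref{eq:cocycle} and \eqref{eq:invariance} give
$W_\xi(0)\propto\Phi^+(0,-\xi^*)\mathbf v(\xi)$. Suppose that
\begin{equation}\label{eq:vanishing}
 \Phi^+(0,-\xi^*)\,\mathbf v(\xi)=0
 \qquad(\xi\in\OO\setminus\{0\},\ |\xi^*|<\delta).
\end{equation}

Choose real Schwartz functions $K_s$ on $\R\times\C$ with
$\widehat K_s(w)=\Phi_s^+(0,-w)$ for $|w|<\delta$. Then
$\int K_s=\alpha_s>0$. Let $\psi$ be the convolution of $(1+|w|^2)^{-3}$
with a nonzero, nonnegative Schwartz function whose Fourier transform has
compact support. Then $\psi(w)\asymp(1+|w|)^{-6}$ and
$|\nabla\psi|\le C\psi$. Consequently,
\[
 |\psi(w-w')-\psi(w)|\le C|w'|(1+|w'|)^6\psi(w).
\]
It follows that $\psi_s=K_s*\psi(t\,\cdot)$ satisfies
$\psi_s(w)=(\alpha_s+O(t))\psi(tw)$, uniformly in $w$. Fix $t>0$ so small
that every $\psi_s$ is positive and the Fourier transform of
$\psi(t\,\cdot)$ is supported in $|w|<\delta$.

For a nonnegative $f\in C_c^\infty(\R)$, put
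\[
 \Psi(u,w)=\sum_s(f*\nu_s)(u)\,\psi_s(w)\ge0.
\]
By \eqref{eq:vanishing}, $\widehat\Psi$ vanishes on $\OO\setminus\{0\}$.
Both $\Psi$ and $\widehat\Psi$ are continuous and $O(|y|^{-6})$ at
infinity, so Poisson summation applies. The sum of $\Psi$ over the dual
lattice thus equals $C\int f$, with $C$ independent of $f$. Keeping a
single term gives
\[
 (f*\nu)(0)\,\psi_1(0)\le C\int f.
\]
Hence $\nu$ has a bounded density, a contradiction. This proves the
existence of $\xi$.

If $(\eta,\sigma\eta)$ has norm below $\delta$, then
$W_\eta(\sigma\eta)\propto
\mathbf w(-\tilde\eta)\,\Phi^-(\eta,0,\sigma\eta)$. Repeat the argument
with the first two coordinates of $V$ exchanged, with $\Phi^-$ in place
of $\Phi^+$, and with $\lambda_s$ in place of $\nu_s$. If all these
products vanished, then $\lambda_1$ would have a bounded density.
\end{proof}

The two amplitudes in Lemma~\ref{lem:seeds} need not agree. Analyticity
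allows us to connect them.

\begin{lemma}\label{lem:loop}
There are pairs $(\xi_j,z_j)$, $1\le j\le6$, with $W_{\xi_j}(z_j)\ne0$
and
\[
 z_1=0,\qquad |z_{j+1}|=|z_j-\sigma\xi_j|\quad(j<6),\qquad
 z_6=\sigma\xi_6.
\]
\end{lemma}

\begin{proof}
Say that $\xi$ links $x$ to $x'$ if $W_\xi(z)\ne0$ for some $z$ with
$|z|=x$ and $|z-\sigma\xi|=x'$. Take $\xi,\eta$ from
Lemma~\ref{lem:seeds} with $\delta=\varepsilon/2$, and put
$a=|\sigma\xi|$ and $b=|\sigma\eta|$.

Apply that lemma again, with a much smaller $\delta$. We obtain $\xi_1$
linking $0$ to some $a'>0$, and $\xi_6$ linking some $b'>0$ to $0$. By
continuity of $W_\xi$ at $0$ and of $W_\eta$ at $\sigma\eta$, we may
arrange that $\xi$ links $a'$ to every point of $[a-a',a+a']$, and that
$\eta$ links every point of $[b-b',b+b']$ to $b'$.

The zero sets of $W_\xi$ and $W_\eta$ have area zero. So do their images
under the Lipschitz maps $z\mapsto(|z|,|z-\sigma\xi|)$ and
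$z\mapsto(|z|,|z-\sigma\eta|)$. The lengths $a,b,\sqrt{a^2+b^2}$ form a
nondegenerate triangle. Thus, for almost every $(x,x',x'')$ near
$(a,\sqrt{a^2+b^2},b)$, the seed $\eta$ links $x$ to $x'$ and the seed
$\xi$ links $x'$ to $x''$. The list $\xi_1,\xi,\eta,\xi,\eta,\xi_6$ now
passes through the amplitudes $0,a',x,x',x'',b',0$.
\end{proof}

\section{Gluing and delayed differences}\label{sec:returns}

Fix the loop in Lemma~\ref{lem:loop}. Choose $\delta_0>0$ so that $W$ is
defined and nonzero on the compact set
\[
 \mathcal A=\{\pm(\xi_j,z):1\le j\le6,\ |z-z_j|\le\delta_0\}.
\]
A \emph{configuration} is a list $(\eta_i,n_i)_{i=1}^J$ with
$\eta_i\in\{\pm\xi_1,\ldots,\pm\xi_6\}$ and integer times
$n_1<\cdots<n_J$. Its oscillation is
\[
 z(n)=-\sum_{n_i<n}\zeta^{n-n_i}\sigma\eta_i.
\]

\begin{lemma}\label{lem:gluing}
There are $n_*$ and $C$ with the following property. Suppose that
$n_{i+1}-n_i\ge n_*$ and $(\eta_i,z(n_i))\in\mathcal A$ for all $i$. For
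an integer $N\ge n_J+n_*$, put $\omega=\sum_i\gamma^{N-n_i}\eta_i$. Then
\[
 \max_s|\widehat\nu_s(\omega)|\ge
 \exp\Bigl(-CJ-C\sum_{n\le N}|z(n)|^2\Bigr).
\]
\end{lemma}

\begin{proof}
We first cross a single seed. For $(\eta,z)\in\mathcal A$ and
$y=(\eta,0,z)$, consider $B=M(T^ky)\cdots M(T^{1-k}y)$. Write
$B=A_+B_0A_-$, where $B_0$ is the matrix product in \eqref{eq:weight}.
Apply the contraction property to $A_-$ and \eqref{eq:rank-one} to $A_+$.
As $k\to\infty$, we obtain
\[
 B(\one+h)\propto W_\eta(z)(\one+h_+)+o(1),\qquad\|h_+\|\le\theta,
\]
uniformly on $\mathcal A$ and for $\|h\|\le1$. Fix a large $k$. Then $B$
maps $\mathcal K$ into its interior. By compactness, there is $c_*>0$
such that
\begin{equation}\label{eq:window}
 Bx\in\mathcal K,\qquad|\alpha Bx|\ge c_*|\alpha x|
 \qquad(x\in\mathcal K),
\end{equation}
and this remains true after a uniformly small perturbation of $y$.

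Now put $x_n=\mathbf v(\gamma^{n-N}\omega)$. By \eqref{eq:cocycle} and
periodicity, $x_n=M(y_n)x_{n-1}$, where
\[
 y_n=\Bigl(\sum_{n_i\ge n}\gamma^{n-n_i}\eta_i,\
 -\sum_{n_i<n}\gamma^{n_i-n}\tilde\eta_i,\ z(n)\Bigr).
\]
We have $y_{n+1}\equiv Ty_n$ modulo $\OO$, and
$y_{n_i}=(\eta_i,0,z(n_i))+O(\gamma^{-n_*})$. If $n_*>2k$ is large
enough, \eqref{eq:window} therefore applies on each window
$n_i-k<n\le n_i+k$.

Outside these windows, $|z(n)|<2\varepsilon$, and the first two
coordinates of $y_n$ are $O(\gamma^{-\min_i|n-n_i|})$. For large $k$,
this gives $M(y_n)\in\mathcal U$. Since $x_n\to\one$ as $n\to-\infty$, we
have $x_n=c_n(\one+h_n)\in\mathcal K$ throughout each of the $J+1$
remaining stretches.

The linear term of $\alpha(M(y)-P)\one$ is purely imaginary. Thus, on
each stretch, \eqref{eq:cone} gives
\[
 \log|c_n/c_{n-1}|\ge-C\bigl(|y_n|^2+\|h_{n-1}\|^2\bigr),
 \qquad\|h_n\|\le\theta\|h_{n-1}\|+C|y_n|.
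\]
The second inequality yields $\sum\|h_{n-1}\|^2\le C+C\sum|y_n|^2$, while
$\sum|y_n|^2\le C+\sum|z(n)|^2$. Adding the losses from the stretches and
the $J$ windows proves the lemma.
\end{proof}

We next iterate delayed differences, as in \cite[Sections~4--5]{CFMZ2}.

\begin{proposition}\label{prop:energy}
Along a sequence of integers $N\to\infty$,
\[
 \int_{|u|\le C\gamma^N}|\widehat\nu(u)|^2\,du\ge N^{5-o(1)}.
\]
\end{proposition}

\begin{proof}
For a configuration $(\xi_j,n_j)_{j=1}^6$ with $n_1=0$,
\[
 z(n_{j+1})=\zeta^{n_{j+1}-n_j}\bigl(z(n_j)-\sigma\xi_j\bigr).
\]
The powers of $\zeta$ are dense in the circle. By Lemma~\ref{lem:loop},
we can choose gaps of length at least $n_*$ so that
$|z(n_j)-z_j|\le\delta_0/2$ and the final amplitude is at most
$\delta_0/12$. Taking the first gap large also ensures that
$\omega_0=\sum_j\gamma^{-n_j}\xi_j\ne0$. Call this configuration
$\mathcal C_0$, and put $\ell=n_6+n_*$.

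Let $R_k=\lceil\exp((5/2)^{k+k_0})\rceil$. Let $b_k$ be the least
minimizer of $|1-\zeta^b|$ over the integers $1\le b\le R_k$, and set
$L_k=3^k\ell b_k$. The sequence $(b_k)$ is nondecreasing. By Dirichlet's
theorem, for a large fixed $k_0$,
\begin{equation}\label{eq:return}
 |1-\zeta^{L_k}|\le2\pi\,3^k\ell/R_k\le1/2\qquad(k\ge0).
\end{equation}
Form $\mathcal C_{k+1}$ by adjoining to $\mathcal C_k$ its negative,
delayed by $L_k$. The last time in $\mathcal C_k$ is
$d_k=n_6+\sum_{j<k}L_j$. We have $d_k+n_*\le L_k$, so all gaps remain at
least $n_*$.

Let $z^{(k)}$ be the oscillation of $\mathcal C_k$, and let $\Delta_k$ be
its constant modulus after time $d_k$. Then
\[
 z^{(k+1)}(n)=z^{(k)}(n)-z^{(k)}(n-L_k),\qquad
 \Delta_{k+1}=|1-\zeta^{L_k}|\Delta_k.
\]
Since $\prod_{j<k}R_j=R_k^{2/3+o(1)}$, we obtain from \eqref{eq:return}
\[
 \Delta_k\le R_k^{-2/3+o(1)},\qquad L_k\le R_k^{1+o(1)},\qquad
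 d_k\le R_k^{2/5+o(1)}.
\]
Let $E_k^2=\sum_{n\le d_k}|z^{(k)}(n)|^2$. Up to time $d_{k+1}$, the
sequence $z^{(k+1)}$ is the sum of two disjointly supported sequences of
norm $E_k$ and a tail of length $L_k$ and modulus $\Delta_k$. Hence
$E_{k+1}\le\sqrt2E_k+\sqrt{L_k}\Delta_k$, and $E_k^2=O(2^k)$.

For large $k$, put $N=10R_k$ and join five copies of $\mathcal C_k$, with
arbitrary integer delays
\[
 \tau_l\in[(2l-2)R_k,(2l-1)R_k),\qquad1\le l\le5.
\]
At each entry, the oscillation differs from the corresponding value in
$\pm\mathcal C_0$ by at most
$\sum_{j<k}\Delta_j+4\Delta_k\le6\Delta_0\le\delta_0/2$. Thus
Lemma~\ref{lem:gluing} applies, with $J=30\cdot2^k$ and
\[
 \sum_{n\le N}|z(n)|^2\le25(E_k^2+N\Delta_k^2)=O(2^k).
\]
Since $2^k=o(\log N)$, it gives
$\max_s|\widehat\nu(s\omega)|\ge N^{-o(1)}$ at each of the frequencies
\[
 \omega=\omega_0\prod_{j<k}(1-\gamma^{-L_j})
 \sum_{l=1}^5\gamma^{N-\tau_l}.
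\]
The product lies between a positive constant and one. Comparing the
first delays that differ shows that these $R_k^5$ frequencies are
$1$-separated for large $k$. They are all $O(\gamma^N)$. As
$\widehat\nu$ is Lipschitz, each contributes at least $N^{-o(1)}$ to
$\sum_s\int|\widehat\nu(su)|^2du$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quartic}]
Suppose that $\dimH\nu=1$. By Theorem~\ref{thm:main}, $Z_n\le1$ for all
$n$. Plancherel's theorem for $\nu*\mathbf1_{[0,2^{-n-1}]}$ and
Lemma~\ref{lem:submult} then give
\[
 \int_{|u|\le2^n}|\widehat\nu(u)|^2\,du\le C2^nS_n\le Cn^4.
\]
This is incompatible with Proposition~\ref{prop:energy}. Hence
$\pi_n(g)\le r(g)$ for all $n$ and $g$.

Conversely, suppose that these inequalities hold. By \eqref{eq:w} and
\eqref{eq:multiplicity},
\[
 \nu(I)\le w(G(I))\le Cn^32^{-n}\qquad(I\in\mathcal D_n).
\]
This proves the stated bound for intervals, and implies $\dimH\nu=1$.
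\end{proof}

For the equal-weight Bernoulli convolutions, the existence of a map with
$\pi_n(g)>r(g)$ goes back in substance to Feng~\cite[Theorem~1.2]{Feng}.
We include the count.

\begin{corollary}[{\cite[Theorem~1.1]{CFMZ2}}]\label{cor:fair}
The equal-weight Bernoulli convolution of every quartic Salem number has
Hausdorff dimension less than one.
\end{corollary}

\begin{proof}
If $\beta>2$, take $n=1$ in Theorem~\ref{thm:quartic}. By
\cite[Proposition~3.1]{CFMZ2}, there are two other cases. They are the
roots $\beta_1>1.71$ and $\beta_2>1.8$ of
\[
 X^4-X^3-X^2-X+1\quad\text{and}\quad X^5-X^4-X^3-X^2-X+1.
\]
At $\beta_2$, the words $100001$ and $011110$ give the same map, and
$2\cdot2^{-6}>\beta_2^{-6}$.

At $\beta_1$, the words $10001$ and $01110$ give the same map. The word
$0111000111000\ldots$ of length $3j+2$ contains one of them at each of
the positions $0,3,\ldots,3j-3$. Any set of these $j$ occurrences with no
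two consecutive can be complemented without changing the map. There are
at least $1.6^j$ such sets, so this map has probability at least
$5^{-j}/4$. Since $\beta_1^3>5$, this exceeds $\beta_1^{-3j-2}$ for
large $j$.
\end{proof}

\section{An absolutely continuous measure in every degree}
\label{sec:example}

Let $\beta$ again be an arbitrary Salem number. We will find a step
function $f\ge0$ such that a positive combination of translates of $f$
equals a positive combination of smaller copies of $f$, some of them
reflected. One further convolution turns this identity into
self-similarity.

Let $\mathcal R$ be the convolution algebra of finitely supported real
measures on $\OO\cong\Z^d$. It is a ring of Laurent polynomials. Extend
the trace pairing to $V$, and write
\[
 \langle x,y\rangle=xu+\langle x^*,w\rangle,\qquad
 x^*=(\tilde x,\sigma x),\quad y=(u,w).
\]
For $F\in\mathcal R$, put $F(y)=\int e^{\langle x,y\rangle}dF(x)$. For
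$y\ne0$, let $\operatorname{in}_yF$ be the restriction of $F$ to the
points of its support that maximize $\langle x,y\rangle$. Let
$\mathcal R_+$ be the set of nonzero nonnegative measures in
$\mathcal R$. We use the following published result.

\begin{theorem}[{Einsiedler--Mouat--Tuncel \cite[Theorem~1.3]{EMT}}]
\label{thm:EMT}
A submodule of $\mathcal R^n$ meets $\mathcal R_+^n$ if it contains
\begin{enumerate}
\item[(a)] for each $y\in V$, a vector $(A_j)$ with $A_j(y)>0$ for all
$j$, and
\item[(b)] for each $y\ne0$, a vector $(A_j)$ with
$\operatorname{in}_yA_j\in\mathcal R_+$ for all $j$.
\end{enumerate}
\end{theorem}

Choose a probability measure $\mu\in\mathcal R_+$, supported on positive
numbers, such that $\int x^*d\mu=0$ and
\[
 \Theta(w)=\int\langle x^*,w\rangle^2d\mu(x)
\]
is positive definite. We also require every coefficient of $\Theta$, as a
quadratic form in $v,z_j,\bar z_j$, to be nonzero.

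To obtain $\mu$, translate a large symmetric box in $\OO$ by a high power
of $\beta$. Since $(\beta^n)^*$ is bounded, the resulting points are
positive and the convex hull of their images $x^*$ has $0$ in its
interior. Choose positive weights for which $x^*$ has mean zero. The
points $x^*$ lie on no quadric, so the second moments can be perturbed
freely while the mass and the mean stay fixed. Put $\bar x=\int x\,d\mu>0$.

For $r=\pm\beta^{-k}$, let $\mu_r$ be the image of $\mu$ under
multiplication by $r$. Then $\mu_r(y)=\mu(ry)$, where $r$ acts on $V$
through its conjugates. Define
\[
 F=\mu-\delta_0,\qquad G_r=\operatorname{sgn}(r)(\mu_r-\delta_0),\qquad
 \mathcal S=\{\pm\beta^{-k}:k_0\le k\le k_0+d^2\},
\]
where $\delta_0$ now denotes the unit mass at zero.

\begin{proposition}\label{prop:identity}
If $k_0$ is large, there are $Q,A_r\in\mathcal R_+$ with
$QF=\sum_{r\in\mathcal S}A_rG_r$.
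\end{proposition}

\begin{proof}
We apply Theorem~\ref{thm:EMT} to the module of linear relations among
$-F$ and the $G_r$. List these elements as $(H_j)$. For two distinct
indices $a,b$ and any $X\in\mathcal R$, one such relation is
\[
 A_a=-XH_b-\sum_{j\ne a,b}H_j,\qquad A_b=XH_a,\qquad
 A_j=H_a\quad(j\ne a,b).
\]
If $H_a(y)>0>H_b(y)$, a large constant $X$ gives (a) at $y$. If
$\operatorname{in}_yH_a$ and $-\operatorname{in}_yH_b$ lie in
$\mathcal R_+$, a unit mass $X$ at a point with large
$\langle x,y\rangle$ gives (b). For $y\ne0$, it therefore suffices to
find two elements of opposite signs.

Put $\phi(t)=\min(t,t^2)$. The support of $\mu$ spans $V$, and
$e^t\ge1+t+c\phi(|t|)$. Also, $\log\mu(0,w)\le C\phi(|w|)$, since $x^*$
is bounded and has mean zero. Hence, for some $c>0$,
\[
 \mu(y)\ge1+\bar xu+c\phi(|y|),\qquad
 \mu(y)\le e^{cu+C\phi(|w|)}\quad\text{if }u\le0.
\]
Let $r=\beta^{-k_0}$, and note that $|rw|\ge|w|$. If $y\ne0$ and
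$\mu(ry)\le1$, the first inequality gives $u<0$ and
$\phi(|w|)\le Cr|u|$. For large $k_0$, the second then gives
\begin{equation}\label{eq:implication}
 y\ne0,\ \ \mu(ry)\le1\quad\Longrightarrow\quad
 u<0,\ \ \mu(y)\le e^{cu/2}.
\end{equation}

Consider (a) at $y\ne0$. By strict convexity, $G_r(y)>G_{-r}(y)$. We are
done if these numbers have opposite signs. If $G_r(y)\le0$, then
$-F(y)>0>G_{-r}(y)$ by \eqref{eq:implication}. If $G_{-r}(y)\ge0$, then
\eqref{eq:implication} at $-y$ gives $u>0$, so $G_r(y)>0>-F(y)$.

For (b), consider the numbers $\langle x,ry\rangle$ on the support of
$\mu$. They are not all zero. If both signs occur, the initial forms of
$G_r$ and $G_{-r}$ are positive and negative, respectively. If none is
negative, then $u>0$, and the initial forms of $G_r$ and $-F$ are
positive and negative. If none is positive, then \eqref{eq:implication}
gives $\mu(ty)\to0$ as $t\to\infty$. In this case
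$\operatorname{in}_y(-F)=\delta_0$, while the initial form of $G_{-r}$ is
negative.

It remains to check (a) at $y=0$. Localize $\mathcal R$ at this point.
Let $\mm$ be the maximal ideal, and let $\mathcal I$ be the ideal
generated by the $G_r$ with $r\in\mathcal S$. Modulo powers of $\mm$, we
identify elements with their Taylor polynomials in $y$. Put
$\mathcal N=G_{\beta^{-k_0}}\mm+\mm^3$. Reduction modulo $\mathcal N$
discards the terms of degree at least three and the quadratic terms
divisible by $u$. With $\Theta_k(w)=\Theta(\beta^{-k}w)$, we thus have
\begin{equation}\label{eq:Taylor}
 F\equiv\bar xu+\tfrac12\Theta,\qquad
 G_{\pm\beta^{-k}}\equiv\beta^{-k}\bar xu\pm\tfrac12\Theta_k
 \pmod{\mathcal N}.
\end{equation}

The quadratic monomials in $v,z_j,\bar z_j$ are eigenvectors for the
substitution $w\mapsto\beta w$. Their eigenvalues are products
$\lambda_1\lambda_2$ of conjugates of $\beta$, and have modulus at most
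one. Only the monomials $z_j\bar z_j$ have eigenvalue one, and all other
eigenvalues are simple. Indeed, if
$\lambda_1\lambda_2=\lambda_3\lambda_4\ne1$, apply a Galois automorphism
sending $\lambda_1$ to $\beta$. Comparing moduli shows that $\lambda_3$
or $\lambda_4$ equals $\lambda_1$.

Any $d^2+1$ consecutive forms $\Theta_k$ span the same invariant space.
By the choice of $\Theta$, its complexification contains every quadratic
monomial other than the $z_j\bar z_j$. Every cubic monomial in $w$ is
divisible by one of these. By \eqref{eq:Taylor},
$\Theta_k\equiv G_{\beta^{-k}}-G_{-\beta^{-k}}$ modulo $\mathcal N$, and
the cubic monomials divisible by $u$ come from $\mm\mathcal N$. Hence
\[
 \mm^3\subset\mm\mathcal I+\mm\mathcal N\subset\mm\mathcal I+\mm^4.
\]
Nakayama's lemma gives $\mm^3\subset\mm\mathcal I$, and therefore
$\mathcal N\subset\mm\mathcal I$.

The forms $\Theta_{-k_0}$ stay bounded as $k_0\to\infty$. Expressing them
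in terms of $\Theta_0,\ldots,\Theta_{d^2}$ and shifting the indices gives
$\Theta=\sum_ka_k\Theta_k$. Here $k_0\le k\le k_0+d^2$, and the real
numbers $a_k$ are bounded independently of $k_0$. Put
\[
 c_{\pm\beta^{-k}}=\Bigl(\sum_{r\in\mathcal S}|r|\Bigr)^{-1}\pm\frac{a_k}2.
\]
These numbers are positive for large $k_0$. By \eqref{eq:Taylor},
$F-\sum_rc_rG_r\in\mathcal N\subset\mm\mathcal I$. Clearing denominators
gives a relation $QF=\sum_rA_rG_r$ in $\mathcal R$ with $Q(0)=1$ and
$A_r(0)=c_r>0$. This proves (a) at $y=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $f(t)=\mu((t,\infty))$ for $t\ge0$, and $f(t)=0$ for $t<0$. The
distributional derivatives of $f$ and $f(\cdot/r)$ are $-F$ and $-G_r$.
Proposition~\ref{prop:identity} therefore gives
\[
 Q*f=\sum_{r\in\mathcal S}A_r*f(\cdot/r).
\]
After convolving both sides with the reflection of $Q$ and normalizing,
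we may assume that $Q$ is a symmetric probability measure.

Write $r_*$ for the image of a measure under multiplication by $r$. Put
$Q_j=(\beta^{-j})_*Q$ and $\eta=Q_0*Q_1*\cdots$. Let $\nu_0$ be the
probability measure with density $f/\bar x$, and set $\nu=\nu_0*\eta$.
The density of $\nu$ is at most $1/\bar x$.

We have $Q*\nu_0=\sum_r|r|\,A_r*r_*\nu_0$. Since $Q$ is symmetric,
$r_*\eta=Q_k*Q_{k+1}*\cdots$ for $r=\pm\beta^{-k}$. It follows that
\[
 \nu=\sum_{r=\pm\beta^{-k}\in\mathcal S}B_r*r_*\nu,\qquad
 B_r=|r|\,A_r*Q_1*\cdots*Q_{k-1}\in\mathcal R_+.
\]
Comparing total masses shows that the masses of the $B_r$ add up to one.
Thus $\nu$ is the self-similar measure of the finitely many maps
$x\mapsto rx+t$, where $r\in\mathcal S$ and $t\in\OO$ is an atom of
$B_r$, with weights $B_r(\{t\})$.
\end{proof}

\end{document}
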